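\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3.2cm]{geometry}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem{exam}[prop]{Example}
\numberwithin{equation}{section}

\newcommand{\IZ}{\mathbb Z}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IR}{\mathbb R}
\newcommand{\IP}{\mathbb P}
\newcommand{\ko}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\ch}{\mathrm{ch}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\PSL}{PSL}

\title[Transcendental volumes on threefolds]{Infinitely many flips: from Markov numbers to transcendental volumes on threefolds}
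\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a line bundle on a smooth complex projective threefold whose volume is transcendental. Volumes on surfaces are rational, so this is the smallest possible dimension.

The volume is computed by an infinite sequence of toric flips at a cusp of a Siegel modular threefold. It is a series in Markov numbers and their derivatives, and we determine exactly when such a series is algebraic.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $X$ be a complex projective variety of dimension $n$ and $L$ a line bundle on $X$. The volume
\[
\vol(L)=\limsup_{m\to\infty}\frac{h^0(X,mL)}{m^n/n!}
\]
measures the growth of the section ring of $L$. It equals $L^n$ if $L$ is nef and extends to a continuous function on $N^1(X)_\IR$. On a surface it is rational because of the Zariski decomposition \cite[Sect.~2.2.C, 2.3.E]{Laz}.

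Cutkosky's construction of projective bundles over abelian surfaces \cite{Cut} gives irrational volumes on threefolds, see also \cite{BKS}. With the same construction K\"uronya, Lozovanu and Maclean found a transcendental volume on a fourfold \cite{KLM}, and Borntr\"ager and Nickel realised many further numbers as volumes \cite{BN}. In these examples the volume is the integral of a polynomial over a semialgebraic region. For a threefold the region is an interval with algebraic end points, so the method leaves open whether volumes in dimension three are always algebraic. We show that they are not.

\begin{mainthm}\label{thm:A}
There is a big line bundle on a smooth complex projective threefold whose volume is transcendental.
\end{mainthm}

Our volumes are infinite series rather than integrals. To write them down, call a pair $(\alpha,\beta)$ of vectors in $\IZ_{\ge0}^2$ with $\det(\alpha,\beta)=1$ an \emph{edge}, and $\alpha,\beta$ its \emph{vertices}. The edges form a binary tree with root $(\alpha_0,\beta_0)=((1,0),(0,1))$, in which the children of $(\alpha,\beta)$ are $(\alpha,\alpha+\beta)$ and $(\alpha+\beta,\beta)$. Given positive integers $p,q$ we define numbers $\mu_\gamma=\mu_{-\gamma}$ and $u_\gamma=u_{-\gamma}$ by
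\[
\mu_{\alpha_0}=\mu_{\beta_0}=\mu_{\alpha_0-\beta_0}=1,\qquad (u_{\alpha_0},u_{\beta_0},u_{\alpha_0-\beta_0})=(q,-p,p-q),
\]
and, for every edge,
\begin{equation}\label{eq:rec}
\mu_{\alpha+\beta}\,\mu_{\alpha-\beta}=\mu_\alpha^2+\mu_\beta^2,\qquad
u_{\alpha+\beta}+u_{\alpha-\beta}=2\,\frac{\mu_\alpha^2u_\alpha+\mu_\beta^2u_\beta}{\mu_\alpha^2+\mu_\beta^2}.
\end{equation}
The $\mu_\gamma$ are the Markov numbers, and the $\mu_\gamma u_\gamma$ are shadows of them in the sense of Ovsienko \cite{Ovs}. There is a unique infinite path $(\alpha_k,\beta_k)_{k\ge0}$ starting at the root along which $u_{\alpha_k}>0\ge u_{\beta_k}$. We put
\[
\sigma(p,q)=\sum_{k\ge0}\theta_k,\qquad
\theta_k=(u_{\alpha_k}-u_{\beta_k})^3\,\frac{\mu_{\alpha_k}^2\mu_{\beta_k}^2}{(\mu_{\alpha_k}^2+\mu_{\beta_k}^2)^2}.
\]

\begin{mainthm}\label{thm:B}
There are a smooth complex projective threefold $X$ and line bundles $B_1,B_2$ on $X$ such that for all positive integers $p,q$
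\[
\vol(pB_1+qB_2)=(pB_1+qB_2)^3+12\,\sigma(p,q).
\]
\end{mainthm}

Each term of the series is the contribution of one flip. The arithmetic of the sum is governed by the following dichotomy.

\begin{mainthm}\label{thm:C}
If $u_{\beta_k}=0$ for some $k$, then $\sigma(p,q)$ is rational. Otherwise it is transcendental. The second case occurs whenever $3\mid p+q$ and $3\nmid p$.
\end{mainthm}

Theorem~\ref{thm:A} follows by taking $B_1+2B_2$, which is big because its volume is nonzero.

The geometric part of the proof uses the relation between Markov numbers and the modular torus found by Cohn \cite{Cohn}, in the language of Penner's $\lambda$-lengths \cite{Pen}. For Theorem~\ref{thm:C} the difficulty is that we know almost nothing about the path. If it keeps vertices for arbitrarily long stretches, we apply Liouville's inequality. If not, we use a form of Mahler's method \cite{Mah}. That this method applies along a non-periodic sequence of substitutions goes back to Loxton and van der Poorten \cite{LvdP}, and our auxiliary polynomial is in the spirit of \cite{AF}. We prove everything we need from it.

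\section{Markov numbers and their derivatives}\label{sec:markov}
Let $m_{\alpha_0},m_{\beta_0},m_{\alpha_0-\beta_0}$ be the coordinates on $\IR_{>0}^3$ and define rational functions $m_\gamma=m_{-\gamma}$ by $m_{\alpha+\beta}m_{\alpha-\beta}=m_\alpha^2+m_\beta^2$. They are homogeneous of degree one and take the value $\mu_\gamma$ at $\mathbf 1=(1,1,1)$. The function $J(x,y,z)=xyz/(x^2+y^2+z^2)$ is the same for all triples $(m_\alpha,m_\beta,m_{\alpha\pm\beta})$. On the \emph{Markov surface} $M=\{J=1/3\}$ we have
\begin{equation}\label{eq:vieta}
m_{\alpha+\beta}+m_{\alpha-\beta}=3m_\alpha m_\beta .
\end{equation}
The vector $\partial=(q,-p,p-q)$ is tangent to $M$ at $\mathbf1$, and \eqref{eq:rec} says that $u_\gamma=\partial\log m_\gamma$.

\begin{lem}\label{lem:mod3}
The numbers $\mu_\gamma$ and $\mu_\gamma u_\gamma$ are integers. If $3\mid p+q$ and $3\nmid p$, then no $u_\gamma$ vanishes.
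\end{lem}

\begin{proof}
Integrality follows from \eqref{eq:vieta} and its derivative. The latter also gives $\partial m_{\alpha+\beta}\equiv-\partial m_{\alpha-\beta}\bmod 3$, and none of $q,-p,p-q$ is divisible by $3$.
\end{proof}

For an edge $(\alpha,\beta)$ we abbreviate
\[
x=\mu_\alpha,\quad y=\mu_\beta,\quad z=\mu_{\alpha+\beta},\quad z^-=\mu_{\alpha-\beta},\quad w=\frac{x^2y^2}{(x^2+y^2)^2},
\]
and add an index $k$ for the $k$-th edge of the path. By induction $z^-\le\max(x,y)$, hence $2xy\le z\le3xy$ and $w\le 1/(2z^-)^2$. Now $\pm(\alpha_j-\beta_j)$ is the vertex dropped in the $j$-th step, a vertex is dropped at most once, and $z_{j+1}\ge2z_j$. Therefore
\begin{equation}\label{eq:tail}
\sum_{j>k}w_j\le\frac1{\min(x_k,y_k)^2}.
\end{equation}

Let $e_\gamma\in\IR^3$ be the gradient of $\log m_\gamma$ at $\mathbf1$, and $e_*=\frac13(1,1,1)$ that of $\log J$. All these vectors have coordinate sum one, so we can define $\nu_\gamma=(a_\gamma,b_\gamma)\in\IQ^2$ by
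\[
e_\gamma-e_*=a_\gamma(e_{\alpha_0}-e_*)+b_\gamma(e_{\beta_0}-e_*).
\]
Then $u_\gamma=\det(\nu_\gamma,(p,q))$. We write $|\nu|$ for the coordinate sum of $\nu\in\IR^2$.

\begin{lem}\label{lem:linear}
Let $(\alpha,\beta)$ be an edge and $\nu=(a,b)\in\IR^2$.
\begin{enumerate}
\item The vectors $e_\alpha,e_\beta,e_{\alpha-\beta}$ form a basis of $\IR^3$, in which the coefficients of $e_*$ lie in $[-1,1]$.
\item In this basis the coefficient of $e_{\alpha-\beta}$ in $(2a-b,2b-a,-a-b)$ is $-\det(\nu_\alpha-\nu_\beta,\nu)$.
\item We have $\nu_{\alpha+\beta}=A\nu_\alpha+B\nu_\beta$ with $A,B>1$, and $0<\det(\nu_\alpha,\nu_\beta)<3$.
\item If $\nu$ lies in the cone spanned by $\nu_\alpha$ and $\nu_\beta$, then $0\le\det(\nu_\alpha-\nu_\beta,\nu)\le3|\nu|$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The first claim follows by induction from
\begin{equation}\label{eq:e}
e_{\alpha+\beta}+e_{\alpha-\beta}=2\,\frac{x^2e_\alpha+y^2e_\beta}{x^2+y^2}.
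\end{equation}
Differentiating $\log J$ gives $e_*=\sum_{\gamma}(1-2\mu_\gamma^2/\sum_{\gamma'}\mu_{\gamma'}^2)\,e_\gamma$, where the sums run over either of the triples $\{\alpha,\beta,\alpha\pm\beta\}$. This proves the second claim.

(2) Put $\delta=\alpha-\beta$. By \eqref{eq:e} the bivector $e_\alpha\wedge e_\beta+e_\beta\wedge e_\delta+e_\delta\wedge e_\alpha$ changes its sign if $e_\delta$ is replaced by $e_{\alpha+\beta}$. Passing to a child also transposes two of the three vectors, so the bivector is the same for all edges. Contract it with $(b,-a,a-b)$, which pairs with $e_\gamma$ to $\det(\nu_\gamma,\nu)$. At the root the result is $(2a-b,2b-a,-a-b)$, and at $(\alpha,\beta)$ the coefficient of $e_\delta$ is as stated.

(3) The formula for $e_*$ gives
\[
A=\frac{z^2+y^2-x^2}{z^2-x^2-y^2},\qquad B=\frac{z^2+x^2-y^2}{z^2-x^2-y^2},
\]
with denominator $z(z-z^-)>0$. We claim that $\det(\nu_\alpha,\nu_\beta)=(z-z^-)/xy$. This holds at the root. For the child $(\alpha,\alpha+\beta)$ the right hand side is $(x^2+z^2-y^2)/xyz$, so both sides get multiplied by $B$. The other child is symmetric.

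(4) Write $\nu=r\nu_\alpha+r'\nu_\beta$. By (3) all $|\nu_\gamma|\ge1$, so $r+r'\le|\nu|$, and the determinant is $(r+r')\det(\nu_\alpha,\nu_\beta)$.
\end{proof}

Along the path $(p,q)$ lies in the cone spanned by $\nu_{\alpha_k}$ and $\nu_{\beta_k}$, hence
\begin{equation}\label{eq:bounded}
|u_{\alpha_k}|+|u_{\beta_k}|\le3(p+q).
\end{equation}
Together with \eqref{eq:tail} this shows that $\sigma(p,q)$ converges. The \emph{run} of a vertex $\gamma$ is the set of edges of the path containing it.

\begin{lem}\label{lem:run}
A vertex $\gamma$ on the path has an infinite run if and only if $u_\gamma=0$.
\end{lem}

\begin{proof}
If $u_{\beta_k}=0$, then $u_{\alpha_k+\beta_k}=Au_{\alpha_k}>0$, so $\beta_k$ is kept. Conversely, let $\gamma$ be kept forever and let $\gamma_k$ be the other vertex of the $k$-th edge. Write $(p,q)=r_k\nu_\gamma+r_k'\nu_{\gamma_k}$. As $|\nu_{\gamma_k}|\to\infty$ we have $r'_k\to0$, and $|u_\gamma|\le3r_k'$.
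\end{proof}

\begin{exam}
For $(p,q)=(1,2)$ the pairs $(x_k,y_k)$ are $(1,1)$, $(2,1)$, $(5,1)$, $(5,13)$, $(194,13)$, $(194,7561),\dots$, and
\[
\sigma(1,2)=\frac{27}{4}+\frac{108}{25}+\frac{729}{3380}+\frac{658503}{2446340}+\dots\approx11.5573 .
\]
For $(p,q)=(1,1)$ we have $u_{(1,1)}=0$, and Lemma~\ref{lem:telescope} below gives $\sigma(1,1)=5/2$.
\end{exam}

\section{A threefold with infinitely many flips}\label{sec:geometry}

\subsection{A cusp of a Siegel modular threefold}
Let $W_0$ be the Satake compactification of the moduli space of principally polarised abelian surfaces with a full level six structure, and let $X_{\mathrm{Ig}}\to W_0$ be Igusa's smooth projective desingularisation \cite{Igu}. We recall its toroidal description over a zero-dimensional cusp $o\in W_0$ from \cite{AMRT,Nam}.

The lattice is $\Sym_2(\IZ)$, the integral symmetric matrices, and a linear form $n$ on it gives the character $\chi^n=\exp(2\pi i\,n(\tau)/6)$ on Siegel space. We identify the projectivised cone of positive definite matrices with the hyperbolic plane $\mathbb H$. A point of $\IP^1(\IQ)$, given by a primitive $v\in\IZ^2$, corresponds to the ray through $vv^T$. Thus a $\Gamma(6)$-invariant ideal triangulation of $\mathbb H$ with vertex set $\IP^1(\IQ)$ defines a fan. The quotient by $\Gamma(6)$ of an open subset of the associated toric variety is a proper modification of a neighbourhood of $o$. Its fibre over $o$ is the union of the compact toric curves, which correspond to the $\Gamma(6)$-orbits of arcs. All these fans have the same rays, so the modifications agree away from the fibres over $o$. The Farey triangulation gives $X_{\mathrm{Ig}}$, and we denote its fibre over $o$ by $Z$.

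The commutator subgroup $\Gamma'\subset\PSL_2(\IZ)$ has index six and contains the image of $\Gamma(6)$ with index twelve. The quotient $\Gamma'\backslash\mathbb H$ is a once-punctured torus, on which the Farey triangulation has two triangles and three arcs. Simple ideal arcs on this torus are classified by their slopes, and we choose the marking such that the Farey arcs have slopes $\alpha_0,\beta_0,\alpha_0-\beta_0$. So $Z$ consists of twelve curves of each of these three slopes. We only use divisors whose degree on a component of $Z$ depends only on its slope, and list the degrees in this order.

\begin{prop}\label{prop:X}
There is a smooth projective threefold $X$ containing an analytic neighbourhood of $Z\subset X_{\mathrm{Ig}}$ as an open subset, with line bundles $B_1,B_2$ and a $\IQ$-line bundle $H$ such that
\begin{enumerate}
\item their degrees on $Z$ are $(2,-1,-1)$, $(-1,2,-1)$ and $(1,1,1)$;
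\item each of them has a multiple that is generated by global sections on $X\setminus Z$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{The boundary.} We have $(v+v')(v+v')^T+(v-v')(v-v')^T=2vv^T+2v'v'^T$. So every compact toric curve has self-intersection $-2$ in both toric divisors containing it, and the boundary divisor $S\subset X_{\mathrm{Ig}}$ has degree $-2-2+1+1=-2$ on every component of $Z$.

\emph{Two surface germs.} Let $n$ be the linear form with $n(vv^T)=v_1^2-v_1v_2-v_2^2$. It is invariant under $g=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)\in\Gamma'$ and vanishes on the axis of $g$. The Farey triangles crossed by this axis are the translates under powers of $g$ of the two adjacent triangles
\[
\{(1,0),(0,1),(1,1)\}\quad\text{and}\quad\{(1,0),(1,1),(2,1)\},
\]
on whose vertices $n$ takes the values $(1,-1,-1)$ and $(1,-1,1)$. Hence every Farey triangle is crossed by exactly one $\Gamma'$-translate of the axis, and the arcs which are crossed are those of two of the three slopes.

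Let $T$ be the closure of the union of the hypersurfaces $\{\chi^{n'}=1\}$, $n'\in\Gamma'n$, in a small neighbourhood of $Z$. On such a hypersurface $n'(\operatorname{Im}\tau)=0$, so near a compact toric curve only the axes crossing the two adjacent triangles contribute. Thus in every toric chart, after ordering the coordinates, $T$ is given by
\[
t_1t_3=t_2 .
\]
It follows that $T\cap S\subset Z$, and that the restriction of $T$ to a toric divisor is the reduced sum of its compact curves of the two crossed slopes. The compact curves in a toric divisor form a chain of $(-2)$-curves whose slopes repeat with period three. So $T$ has degree $-2+1=-1$ on the curves of the crossed slopes and degree $2$ on the others. An element of order three in $\PSL_2(\IZ)$ permutes the slopes cyclically, and we obtain germs $T_1,T_2$ with degrees $(2,-1,-1)$ and $(-1,2,-1)$.

\emph{Algebraisation.} The image of $\{\chi^{n'}=1\}$ in the moduli space lies in the Humbert surface of discriminant five, which is algebraic \cite[Ch.~IX]{vdG}. So the image of $T_i$ in $W_0$ is a union of analytic branches at $o$ of an algebraic surface, and it becomes algebraic on an \'etale neighbourhood $(V,o)$ of $(W_0,o)$. Let $f\colon U=X_{\mathrm{Ig}}\times_{W_0}V\to V$. After shrinking $V$ we may assume that the $T_i$ are divisors on $U$ with $T_i\cap S\subset Z$, and that $-S$ is $f$-ample. Then the Weil divisors $f_*T_i$ are Cartier on $V\setminus\{o\}$, and $\ko_U(-mS)=\mathfrak a\ko_U$ for some $m>0$ and some ideal sheaf $\mathfrak a$ on $V$.

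\emph{Compactification.} Choose a normal projective $W\supset V$ such that $f_*T_i$ extends to a Weil divisor $G_i$ that is Cartier on $W\setminus\{o\}$. For this, take any projective compactification, blow up the closures of the $f_*T_i$ away from $o$, dominate the result by a blow-up with centre outside $V$ \cite[I.5.7.12]{RG}, and normalise. Extend $\mathfrak a$ to $W$, and extend $U\to V$ to a resolution $f\colon X\to W$ with $X$ projective and $\mathfrak a\ko_X$ invertible. Let $A$ be so ample that $\ko_W(G_i+A)$ and $\mathfrak a\otimes\ko_W(A)$ are globally generated. Let $B_i$ be the extension to $X$ of the pull-back of $G_i+A$ to $X\setminus Z$, and define $H$ by $2mH=f^*A\otimes\mathfrak a\ko_X$. Sections extend over $Z$, which has codimension two, so both properties hold.
\end{proof}

\subsection{The flips}
Fix $p,q$, and let $\Delta_k$ be the triangulation of the punctured torus with slopes $\alpha_k,\beta_k,\alpha_k-\beta_k$, lifted to $\mathbb H$. Then $\Delta_{k+1}$ arises from $\Delta_k$ by replacing each arc of slope $\alpha_k-\beta_k$ by the other diagonal of the surrounding quadrilateral, which has slope $\alpha_k+\beta_k$. Replacing the neighbourhood of $Z$ in $X$ by the modification given by $\Delta_k$ we obtain a compact Moishezon space $X_k$ with quotient singularities. It contains a curve $Z_k$ with $X_k\setminus Z_k=X\setminus Z$, and $X_0=X$.

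Call $|\det(v,v')|$ the \emph{length} of the arc from $v$ to $v'$. By the Ptolemy relation an arc of slope $\gamma$ has length $\mu_\gamma$. The cone over an arc has multiplicity equal to its length, as one sees by taking $v=(1,0)$. By the Vandermonde determinant the multiplicity of the cone over a triangle is the product of its three lengths.

Let $N$ be a rational linear combination of $B_1,B_2,H$, with vector of degrees $d(N)\in\IQ^3$, and let $N_k$ be its strict transform on $X_k$.

\begin{prop}\label{prop:flip}
Write $d(N)=\sum_\gamma d^k_\gamma\, e_\gamma$, where $\gamma$ runs through the slopes of $\Delta_k$. Then $N_k$ has degree $d^k_\gamma/\mu_\gamma$ on every component of $Z_k$ of slope $\gamma$, and
\[
N_{k+1}^3=N_k^3-12\,\big(d^k_{\alpha_k-\beta_k}\big)^3\,w_k .
\]
\end{prop}

\begin{proof}
The claim on the degrees is clear for $k=0$. Assume it for $k$, drop the index, and put $d=d_{\alpha-\beta}$ and $m=zz^-=x^2+y^2$. Let $n_1,\dots,n_4$ be the primitive generators at the corners of a quadrilateral with old diagonal $n_1n_3$, corresponding to a curve $C$. By Cramer's rule
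\[
z(n_1+n_3)=z^-(n_2+n_4)=:n_0 .
\]
Subdividing all quadrilaterals at these rays gives a common modification $\pi\colon Y\to X_k$ and $Y\to X_{k+1}$ with twelve disjoint exceptional divisors, each of which is mapped to a curve on both sides.

We compute near one of them, with the usual rules of toric intersection theory \cite{CLS}. Let $D_i$ be the divisor of $n_i$, and scale the exceptional divisor $E$ such that $\chi^n$ has divisor $n(n_0)E+\sum n(n_i)D_i$. On $E$ we have $D_1D_3=D_2D_4=0$, and the linear relations give $D_1\equiv D_3$, $D_2\equiv D_4$ and $E\equiv-D_1/z-D_2/z^-$. Since $|\det(n_0,n_1,n_2)|=xym$ we get
\[
ED_1D_2=\frac1{xym},\qquad E^2D_1=-\frac1{z^-xym},\qquad E^3=\frac2{xym^2}.
\]
On $X_k$ the divisors of $n_1$ and $n_3$ intersect in $C/z^-$, and the latter pulls back to $D_3+zE$. Hence $\pi_*(D_1E)=C/m$.

Near $E$ the pull-backs to $Y$ satisfy $N_{k+1}=N_k-aE$ for some $a\in\IQ$. The curve $D_1\cap E$ is contracted in $X_{k+1}$, so
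\[
0=\frac{d}{z^-m}+\frac a{z^-xym},\qquad\text{that is,}\qquad a=-xyd .
\]
Exchanging the roles of the two diagonals shows that $N_{k+1}$ has degree $-d/z$ on the new curve. A curve of slope $\alpha$ meets an exceptional divisor at each of its two ends, with intersection number $x/(xym)$. So $d_\alpha$ is replaced by $d_\alpha+2x^2d/m$, and likewise $d_\beta$ by $d_\beta+2y^2d/m$. By \eqref{eq:e} these numbers and $-d$ are the coefficients of $d(N)$ in the basis $e_\alpha,e_\beta,e_{\alpha+\beta}$.

Finally, $N_k^2E=N_{k+1}^2E=0$ gives $2a^2N_kE^2=a^3E^3$. So each exceptional divisor contributes $3a^2N_kE^2-a^3E^3=a^3E^3/2=-d^3w$ to $N_{k+1}^3-N_k^3$.
\end{proof}

The line bundle $pB_1+qB_2$ does not become nef on any $X_k$, but nearby classes do.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $N=aB_1+bB_2+cH$ and $\nu=(a,b)$. By Proposition~\ref{prop:flip} and Lemma~\ref{lem:linear},
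\begin{equation}\label{eq:step}
N_{k+1}^3-N_k^3=12\,\big(\det(\nu_{\alpha_k}-\nu_{\beta_k},\nu)+3c\,\epsilon_k\big)^3\,w_k
\end{equation}
with constants $\epsilon_k\in[-1,1]$.

Fix $n\ge0$, put $\gamma=\alpha_n+\beta_n$ and $c_n=(p+q)/|\nu_\gamma|$, and consider
\[
N^{(n)}=c_n(a_\gamma B_1+b_\gamma B_2+H).
\]
Then $d(N^{(n)})=3c_ne_\gamma$, so on $X_{n+1}$ the strict transform has non-negative degree on all components of $Z_{n+1}$. It has non-negative degree on all other curves as well, because a multiple is globally generated outside $Z_{n+1}$. So its pull-back to a projective model is nef. As $X$ and $X_{n+1}$ are isomorphic in codimension one, \eqref{eq:step} gives
\[
\vol(N^{(n)})=(N^{(n)})^3+12\sum_{k=0}^n\big(\det(\nu_{\alpha_k}-\nu_{\beta_k},c_n\nu_\gamma)+3c_n\epsilon_k\big)^3\,w_k .
\]
Let $n\to\infty$. Then $c_n\to0$, and $\det(c_n\nu_\gamma,(p,q))=c_nu_\gamma\to0$ by \eqref{eq:bounded}. Since $|c_n\nu_\gamma|=p+q$, we have $c_n\nu_\gamma\to(p,q)$ and thus $N^{(n)}\to pB_1+qB_2$. For $k\le n$ the vector $\nu_\gamma$ lies in the cone spanned by $\nu_{\alpha_k}$ and $\nu_{\beta_k}$, so by Lemma~\ref{lem:linear}(4) the $k$-th summand is $O(w_k)$, uniformly in $n$. The theorem follows from dominated convergence and the continuity of the volume.
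\end{proof}

We record a by-product. For $L=pB_1+qB_2$ the divisor $x_ky_kz_kL_{k+1}$ is Cartier. So by \eqref{eq:step} the partial sums $\sigma_k=\theta_0+\dots+\theta_k$ satisfy
\begin{equation}\label{eq:denominator}
12\,(x_ky_kz_k)^3\,\sigma_k\in\IZ .
\end{equation}

\section{Transcendence of the series}\label{sec:trans}
We fix $p,q$ and write $\sigma=\sigma(p,q)$. Let $h$ be the absolute logarithmic Weil height. \emph{Liouville's inequality} says that $\log|a|\ge-d\,h(a)$ for every nonzero algebraic number $a$ of degree at most $d$. By \eqref{eq:denominator}, \eqref{eq:bounded} and Lemma~\ref{lem:mod3},
\begin{equation}\label{eq:heights}
h(\sigma_k),\ h(u_{\alpha_k}),\ h(u_{\beta_k})=O(\log z_k).
\end{equation}

\subsection{Long runs}
Let $\gamma=\alpha_k+\beta_k$, and let $n\le\infty$ be the length of its run. In this subsection we write $y=\mu_\gamma$, and $x_0,x_1<y$ for the Markov numbers of the $k$-th edge, where $x_1$ belongs to the vertex that is kept in the next step. Define $x_{j+1}=3yx_j-x_{j-1}$ for all $j\ge1$. Then the $(k+j)$-th edge carries the numbers $x_j,y$ for $1\le j\le n$, and the following one carries $x_n,x_{n+1}$. We regard all these numbers as values of functions on $M$, so that we can apply $\partial$, and put
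\[
t_j=\Big(\partial\log\frac{x_j}y\Big)^3\frac{x_j^2y^2}{(x_j^2+y^2)^2}.
\]
With a sign $\epsilon$ that depends only on $\gamma$ we have $\theta_{k+j}=\epsilon t_j$ for $1\le j\le n$ and, if $n<\infty$,
\begin{equation}\label{eq:exit}
\theta_{k+n+1}=\epsilon\Big(\partial\log\frac{x_n}{x_{n+1}}\Big)^3\Big(\frac{x_n}{x_{n+1}}+\frac{x_{n+1}}{x_n}\Big)^{-2}.
\end{equation}

Write $3y=2\cosh\ell$ with $\ell>0$, and abbreviate $\ch=\cosh\ell$ and $\sh=\sinh\ell$. Note that $2\,\sh=\sqrt{9y^2-4}$ is irrational. Put $\delta=\partial\ell=u_\gamma\ch/\sh$.

\begin{lem}\label{lem:telescope}
The number
\[
A_\gamma=\sigma_k+\epsilon\Big(\sum_{j\ge1}t_j-\frac{\delta^3}{4\,\ch^2}\Big)
\]
lies in $\IQ(\sh)$ and has height $O(\log y)$. It differs from its conjugate by $-\frac12\epsilon\delta^3(\sh^{-2}+\ch^{-2})$. If $n<\infty$, then $|\sigma-A_\gamma|\le y^{K-n}$ with a constant $K$ independent of $\gamma$.
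\end{lem}

\begin{proof}
By the recursion and the Markov equation we have $x_j=yc_j/\sh$, where
\[
c_j=\cosh\varphi_j,\qquad\varphi_j=\varphi_0+j\ell,\qquad e^{2\varphi_0}=\frac{x_1-e^{-\ell}x_0}{e^\ell x_0-x_1}.
\]
Put $r_j=\partial\varphi_j=r_0+j\delta$. From $c_j^2+\sh^2=c_{j-1}c_{j+1}$ and the addition formulas we obtain
\[
8\,\sh\cdot t_j=\frac{(c_{j+1}r_{j-1}-c_{j-1}r_{j+1})^3}{c_{j-1}^2c_jc_{j+1}^2}.
\]
Expanding and using $c_{j-1}+c_{j+1}=2\,\ch\cdot c_j$, this equals
\[
2\,\ch\Big(\frac{r_{j-1}^3}{c_{j-1}^2}-\frac{r_{j+1}^3}{c_{j+1}^2}\Big)-\frac{r_{j-1}^2(r_{j-1}+3r_{j+1})}{c_{j-1}c_j}+\frac{r_{j+1}^2(r_{j+1}+3r_{j-1})}{c_jc_{j+1}} .
\]
In the sum over $j\ge1$, the last two kinds of terms give $1/(c_jc_{j+1})$, $j\ge1$, the coefficient
\[
(r_j+\delta)^2(4r_j-2\delta)-r_j^2(4r_j+6\delta)=-2\delta^3 .
\]
Since $\sh/(c_jc_{j+1})=\tanh\varphi_{j+1}-\tanh\varphi_j$, we find
\[
\sum_{j\ge1}t_j=\frac1{8\,\sh}\Big(2\,\ch\Big(\frac{r_0^3}{c_0^2}+\frac{r_1^3}{c_1^2}\Big)-\frac{r_0^2(r_0+3r_2)}{c_0c_1}\Big)+\frac{\delta^3\tanh\varphi_1}{4\,\sh^2}-\frac{\delta^3}{4\,\sh^2}.
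\]
The conjugation of $\IQ(\sh)$ inverts $e^\ell$ and $e^{2\varphi_0}$. So $\delta$, $\tanh\varphi_1$ and the $r_j,c_j$ for $j\le2$ are rational multiples of $\sh$. They are given by fixed rational expressions in $e^\ell$, $x_0,x_1,y$ and $\partial x_0,\partial x_1,\partial y$, so they have height $O(\log y)$. Only the last summand above can be irrational, and the first two claims follow with \eqref{eq:heights}.

For the estimate note that $c_0<\sh$ gives $\varphi_0>-\ell$, hence $e^{-2\varphi_j}\le(2y)^{2-2j}$. Moreover $|r_j|\le jy^{O(1)}$. The difference $\sigma-A_\gamma$ consists of three parts, each of absolute value at most $y^{O(1)-n}$. The first is $\sum_{j>n}t_j$, which is bounded by the formula for $t_j$. The second is $\sum_{j>k+n+1}\theta_j$, which is $O(x_n^{-2})$ by \eqref{eq:tail} and \eqref{eq:bounded}. The third is $\theta_{k+n+1}+\epsilon\delta^3/(4\,\ch^2)$. For this one insert
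\[
\partial\log\frac{x_n}{x_{n+1}}=r_n\tanh\varphi_n-r_{n+1}\tanh\varphi_{n+1},\qquad\frac{x_{n+1}}{x_n}=e^\ell\,\frac{1+e^{-2\varphi_{n+1}}}{1+e^{-2\varphi_n}}
\]
into \eqref{eq:exit}. These differ from $-\delta$ and $e^\ell$ by at most $ny^{O(1)}e^{-2\varphi_n}$.
\end{proof}

\begin{prop}\label{prop:long}
If some run is infinite, then $\sigma$ is rational. If all runs are finite but their lengths are unbounded, then $\sigma$ is transcendental.
\end{prop}

\begin{proof}
If the run of $\gamma$ is infinite, then $u_\gamma=0$ by Lemma~\ref{lem:run}; in particular $\gamma\ne\alpha_0,\beta_0$. So $\delta=0$, and $\sigma=A_\gamma$ is rational.

In the second case choose vertices $\gamma$ with $n\to\infty$, so that also $y\to\infty$, and suppose that $\sigma$ is algebraic. Now $\delta$ is nonzero and bounded. So the difference between $A_\gamma$ and its conjugate is nonzero and tends to zero, which implies $A_\gamma\ne\sigma$ for almost all of these $\gamma$. Liouville's inequality gives $|\sigma-A_\gamma|\ge y^{-O(1)}$, contradicting Lemma~\ref{lem:telescope} for large $n$.
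\end{proof}

\subsection{The tail as a power series}
To an edge we attach the functions $s=1/(3m_\alpha)$ and $t=1/(3m_\beta)$ on $M$. The two functions $1/(3m_{\alpha\pm\beta})$ are the roots $\psi$ of the symmetric equation
\begin{equation}\label{eq:quadratic}
s^2t^2+s^2\psi^2+t^2\psi^2=st\psi .
\end{equation}
Its \emph{small root} is $st\kappa$, where
\[
\kappa=\kappa(s,t)=\frac2{1+\sqrt{1-4s^2-4t^2}}=1+s^2+t^2+\cdots,
\]
and near $\mathbf1$ this is the root belonging to $\alpha+\beta$. So passing to a child is one of the two \emph{moves} $(s,t)\mapsto(s,st\kappa)$ and $(s,t)\mapsto(st\kappa,t)$. The term of our series belonging to the edge is the value on $\partial$ of the symmetric differential
\[
\Theta(s,t)=(\dlog t-\dlog s)^3\frac{s^2t^2}{(s^2+t^2)^2}=-\Theta(t,s).
\]

We now work formally. Let $R=\IQ[[s,t]]$, with maximal ideal $\fm$, and put $\xi=\dlog s$ and $\eta=\dlog t$. Congruences of differentials refer to their coefficients as cubic forms in $\xi,\eta$. With $r=t\kappa$ we have $\Theta(s,st\kappa)=(\dlog r)^3r^2/(1+r^2)^2$. Its coefficients are power series in $s^2$ and $t^2$ that are divisible by $t^2$. For $s=0$ we have $r+1/r=1/t$, and expanding to first order in $s^2$ gives
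\begin{equation}\label{eq:Theta}
\Theta(s,st\kappa)\equiv\Phi(t)+s^2t^2(2\eta^3+6\eta^2\xi)\mod s^2t^2\fm,
\end{equation}
where $\Phi(t)=t^2\big(\dlog(t\kappa(0,t))\big)^3\equiv t^2\eta^3\bmod t^4$.

A finite or infinite word $\omega$ in the two moves produces pairs $(s_j,t_j)$ from $(s_0,t_0)=(s,t)$. We put
\[
F_\omega(s,t)=\sum_{j\ge1}\Theta(s_j,t_j)=\sum_{i=0}^3f_i\,\xi^i\eta^{3-i},\qquad f_i\in R .
\]
The sum converges, because each term is divisible by the square of the entry that has just been dropped. All entries other than $s$ and $t$ are divisible by $st$, so \eqref{eq:Theta} shows
\begin{equation}\label{eq:F}
F_\omega(s,t)\equiv\Phi(t)-\Phi(s)\mod s^2t^2\qquad\text{if $\omega$ contains both moves.}
\end{equation}

\begin{prop}\label{prop:independent}
Let $\omega$ be infinite and not eventually constant. Then $1,f_0,\dots,f_3$ are linearly independent over the algebraic closure of $\IQ(s,t)$.
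\end{prop}

\begin{proof}
We expand $F_\omega$ in new coordinates, centred at a late step of $\omega$, and show that its leading term varies too much for a relation to exist.

\emph{Re-expansion.} Let $k$ be large. The pairs $(s_k,t_k)$ and $(s_{k+1},t_{k+1})$ share one entry. We assume that $t_k=t_{k+1}$; the other case is symmetric and only changes signs. The subfield $\Frac\IQ[[s_{k+1},t_{k+1}]]$ of $\Frac R$ contains all $s_j,t_j$ by \eqref{eq:quadratic}, and hence the $f_i$. Embed it into $\Frac\IQ[[a,b]]$, for new variables $a,b$, by
\[
s_{k+1}\mapsto a,\qquad t_{k+1}\mapsto\psi=ab\,\kappa(a,b).
\]
For the pair $(a,\psi)$ the root of \eqref{eq:quadratic} that is not small is $b$, so $(s_k,t_k)\mapsto(b,\psi)$. For the pair $(b,\psi)$ the root that is not small is $a$, the image of $s_{k+1}$. So the entry dropped in the $k$-th step is mapped to the small root. Continuing in this way, the images of $(s_{k-1},t_{k-1}),\dots,(s_0,t_0)$ arise from $(b,\psi)$ by moves. Hence $F_\omega$ is mapped to
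\[
F_{\omega''}(b,\psi)+\Theta(b,\psi)+\Theta(a,\psi)+F_{\omega'}(a,\psi),
\]
where $\omega''=\omega_k\omega_{k-1}\cdots\omega_2$ and $\omega'=\omega_{k+2}\omega_{k+3}\cdots$. Both words contain both moves. Apply \eqref{eq:Theta} and \eqref{eq:F} and compute modulo $a^2b^2(a,b)$. The terms $\Phi(a)$ and $\Phi(b)$ cancel. The two mixed terms from \eqref{eq:Theta} add up to $2a^2b^2(\dlog ab)^3$, and $2\Phi(\psi)$ contributes the same. So
\[
F_\omega\equiv4a^2b^2(\dlog ab)^3\mod a^2b^2(a,b).
\]

For $j\le k$ the images of $s_j,t_j$ are monomials in $a,b$ times units. Let $\langle s_j\rangle,\langle t_j\rangle\in\IZ^2_{\ge0}$ be their exponents, which form a basis of $\IZ^2$. Let $(\alpha'_j,\beta'_j)$ be the path from the root described by $\omega$. As the pairs arise from each other by moves when read backwards, there is a linear map with $\alpha_j'\mapsto\langle s_j\rangle$ and $\beta_j'\mapsto-\langle t_j\rangle$ for all $j\le k$. If $(P,Q)$ is the vertex of the shared entry, this gives $(1,1)=\pm(P\langle s\rangle-Q\langle t\rangle)$, and therefore
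\begin{equation}\label{eq:leading}
\sum_i f_i\,\xi^i\eta^{3-i}\equiv\pm4a^2b^2(P\xi-Q\eta)^3\mod a^2b^2(a,b).
\end{equation}
Writing $\alpha_0,\beta_0$ in the basis $\alpha'_k,\beta'_k$ also shows $|\langle s\rangle|\ge Q$ and $|\langle t\rangle|\ge P$.

\emph{Valuations.} Pull back the monomial valuation with $a\mapsto1$, $b\mapsto\sqrt2$, and extend it to a valuation $v_k$ on the algebraic closure of $\IQ(s,t,f_0,\dots,f_3)$. Then $v_k(s)$ and $v_k(t)$ are linearly independent over $\IQ$. As $\omega$ is not eventually constant, $P$ and $Q$ tend to infinity with $k$, and $P/Q$ converges to an irrational number $\rho$. From $|Pv_k(s)-Qv_k(t)|=1+\sqrt2$ we get
\[
v_k(s)\to\infty,\qquad v_k(t)/v_k(s)\to\rho .
\]
Let $g\ne0$ be algebraic over $\IQ(s,t)$, say $\sum s^it^j\,G_{ij}(g)=0$ with $G_{ij}\in\IQ[T]$ not all zero. Two monomials of this equation have the same value, and they must involve different powers of $g$. So $v_k(g)=\lambda v_k(s)+\lambda'v_k(t)$ with $(\lambda,\lambda')$ in a finite subset of $\IQ^2$ that is independent of $k$. Since $\rho$ is irrational, the nonzero members of the sequence $|v_k(g)|$ tend to infinity. If $v_k(g)=0$, then the residue of $g$ is a root of the nonzero $G_{ij}$ for which $v_k(s^it^j)$ is smallest. So it lies in a finite subset of $\overline\IQ$ that is independent of $k$.

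\emph{Conclusion.} Suppose that $\sum g_if_i=g$, where $g$ and the $g_i$ are algebraic over $\IQ(s,t)$ and not all $g_i$ vanish. After passing to a subsequence and dividing by one of the $g_i$, we may assume that $\min_iv_k(g_i)=0$ and that the residues $\bar g_i\in\overline\IQ$ do not depend on $k$. The nonzero cubic form $\sum\binom3i\bar g_iP^i(-Q)^{3-i}$ does not vanish for large $k$. By \eqref{eq:leading} we get $v_k(g)=2+2\sqrt2$ for infinitely many $k$, a contradiction.
\end{proof}

\subsection{Bounded runs}

\begin{prop}\label{prop:short}
If the lengths of the runs are bounded, then $\sigma$ is transcendental.
\end{prop}

\begin{proof}
Let $n$ be a bound, and suppose that $\sigma$ is algebraic. We return to the notation $x_k,y_k,z_k$ of Section~\ref{sec:markov} and put $h_k=\log z_k$. For $k\ge n$ we have $\min(x_k,y_k)\ge z_{k-n}$ and $\max(x_k,y_k)=z_{k-1}$, hence
\begin{equation}\label{eq:growth}
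2h_{k-n}\le h_k\le 2h_{k-1}+\log3 .
\end{equation}

\emph{A valued field of sequences.} Fix a non-principal ultrafilter $\mathcal U$ on the indices $k$. On the ring of complex sequences $(a_k)$ with $\log|a_k|\le O(h_k)$ put
\[
v(a)=-\lim_{\mathcal U}\frac{\log|a_k|}{h_k}\in\IR\cup\{\infty\}.
\]
The quotient by the ideal $\{v=\infty\}$ is a field, on which $v$ is a valuation that is trivial on constants. Let $\Omega$ be an algebraic closure of its completion. The sequences in the number field $\IQ(\sigma)$ with $h(a_k)=O(h_k)$ form a subfield $\Lambda\subset\Omega$. For given $g_1,\dots,g_m\in\Lambda$, Liouville's inequality provides a constant $K$ such that
\begin{equation}\label{eq:liouville}
E(g_1,\dots,g_m)=0\quad\text{or}\quad v\big(E(g_1,\dots,g_m)\big)\le Kd
\end{equation}
for all $d$ and all polynomials $E$ over $\IQ$ of degree at most $d$ in each variable. The coefficients of $E$ play no role here, as they do not depend on $k$.

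By \eqref{eq:heights} the field $\Lambda$ contains
\[
s=\Big(\frac1{3x_k}\Big),\quad t=\Big(\frac1{3y_k}\Big),\quad\xi=(-u_{\alpha_k}),\quad\eta=(-u_{\beta_k}),\quad T=(\sigma-\sigma_k).
\]
We have $\xi\ne0$, and $v(\xi),v(\eta)\ge0$ by \eqref{eq:bounded}. For fixed $j\ge0$ the sequences $(1/3x_{k-j})$ and $(1/3y_{k-j})$ have positive values by \eqref{eq:growth}. Passing from $j+1$ to $j$ adds one of these two values to the other. So the Euclidean algorithm for $v(s),v(t)>0$ does not terminate, and these numbers are linearly independent over $\IQ$. Thus evaluation at $s,t$ embeds $R=\IQ[[s,t]]$ into $\Omega$.

Let $\omega$ be the word whose $j$-th letter is the move from the $(k+j-1)$-th to the $(k+j)$-th edge for $\mathcal U$-almost all $k$. It is not eventually constant, since the runs are bounded. For fixed $j$ the coefficients of $\Theta(s_j,t_j)$ are convergent power series, so its value in $\Omega$ is the class of the sequence $(\theta_{k+j})_k$. By \eqref{eq:tail} and \eqref{eq:growth}, the value of $v$ on $(\sigma-\sigma_{k+j})_k$ tends to infinity with $j$. Therefore the coefficients $f_i$ of $F_\omega$ satisfy
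\begin{equation}\label{eq:relation}
T=\sum_{i=0}^3f_i\,\xi^i\eta^{3-i}\quad\text{in }\Omega .
\end{equation}

\emph{The auxiliary polynomial.} We claim that elements $g_1,\dots,g_m\in\Lambda$ that are algebraically independent over $\IQ(s,t)$ remain so over $R$. Multiplying by powers of $s$ we may assume $v(g_i)\ge0$. We use induction on $m$. Suppose that $\Psi(g)=0$ for some nonzero $\Psi\in R[Y_1,\dots,Y_m]$. By induction $\Psi$ has degree $e\ge1$ in $Y_m$, and its leading coefficient $\Psi_e\in R[Y_1,\dots,Y_{m-1}]$ does not vanish at $g$.

Let $E\in\IQ[s,t,Y_1,\dots,Y_m]$ have degree at most $d$ in each variable. Division with remainder gives $\Psi_e^{\,d}E\equiv E'\bmod\Psi$, where $E'\in R[Y_1,\dots,Y_m]$ depends linearly on $E$, has degree less than $e$ in $Y_m$, and has degree $O(d)$ in the other $Y_i$. Put $N=\lfloor d^{5/4}\rfloor$. Requiring all coefficients of $E'$ to lie in $\fm^N$ imposes $O(d^{m-1}N^2)=O(d^{m+3/2})$ linear conditions on $(d+1)^{m+2}$ unknowns. So for large $d$ there is a solution $E\ne0$, and it satisfies
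\[
v\big(E(s,t,g)\big)\ge N\min\{v(s),v(t)\}-d\,v\big(\Psi_e(g)\big).
\]
As $E(s,t,g)\ne0$, this contradicts \eqref{eq:liouville} for large $d$, and the claim is proved.

\emph{Conclusion.} Let $\Bbbk$ be the algebraic closure of $\IQ(s,t)$ in $\Omega$. By the claim the fields $\Bbbk\Lambda$ and $\Bbbk(f_0,\dots,f_3)$ are free over $\Bbbk$. Since $\Bbbk$ is algebraically closed, they are linearly disjoint over $\Bbbk$ \cite[Ch.~VIII, \S4]{Lang}. So by Proposition~\ref{prop:independent} the elements $1,f_0,\dots,f_3$ are linearly independent over $\Lambda$, which contradicts \eqref{eq:relation}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
By Lemma~\ref{lem:run} some run is infinite if and only if some $u_{\beta_k}$ vanishes. So the dichotomy follows from Propositions~\ref{prop:long} and~\ref{prop:short}, and the last statement from Lemma~\ref{lem:mod3}.
\end{proof}

\section{Remarks and open questions}

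\begin{rem}[Other dimensions]
Taking products with projective spaces shows that transcendental volumes occur on smooth complex projective varieties of dimension $n$ if and only if $n\ge3$.
\end{rem}

\begin{rem}[Rational and transcendental rays]
Both cases of Theorem~\ref{thm:C} occur on a dense set of rays in the cone spanned by $B_1$ and $B_2$. For the transcendental case this follows from the congruence condition. The rational case occurs when $(p,q)$ is proportional to some $\nu_\gamma$, and these rays are dense by the proof of Theorem~\ref{thm:B}. Irrational algebraic volumes do not occur for any positive integers $p,q$. We do not know whether the transcendental volumes on different rays are algebraically independent.
\end{rem}

\begin{rem}[Laminations]
In the transcendental case the slopes of the triangulations $\Delta_k$ converge to an irrational number, that is, to a geodesic lamination on the modular torus. This is an algebro-geometric shadow of Mess's correspondence between affine deformations of Fuchsian groups and measured laminations \cite{Mess}, although we did not use it. We do not know for any pair $(p,q)$ in this case whether the limiting slope has bounded partial quotients, which is why we need both Proposition~\ref{prop:long} and Proposition~\ref{prop:short}.
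\end{rem}

\begin{rem}[Periods]
K\"uronya, Lozovanu and Maclean asked whether volumes of line bundles are periods \cite{KLM}. The proof of Theorem~\ref{thm:B} does not provide an integral representation, and we do not know whether $\sigma(1,2)$ is a period.
\end{rem}

\begin{thebibliography}{AMRT}

\bibitem[AF]{AF} B.~Adamczewski and C.~Faverjon, \emph{A new proof of Nishioka's theorem in Mahler's method}, C. R. Math. Acad. Sci. Paris \textbf{361} (2023).

\bibitem[AMRT]{AMRT} A.~Ash, D.~Mumford, M.~Rapoport and Y.-S.~Tai, \emph{Smooth compactifications of locally symmetric varieties}, 2nd ed., Cambridge University Press, 2010.

\bibitem[BKS]{BKS} T.~Bauer, A.~K\"uronya and T.~Szemberg, \emph{Zariski chambers, volumes, and stable base loci}, J. Reine Angew. Math. \textbf{576} (2004).

\bibitem[BN]{BN} C.~Borntr\"ager and M.~Nickel, \emph{Algebraic volumes of divisors}, arXiv:1611.10116.

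\bibitem[Coh]{Cohn} H.~Cohn, \emph{Approach to Markoff's minimal forms through modular functions}, Ann. of Math. \textbf{61} (1955).

\bibitem[CLS]{CLS} D.~Cox, J.~Little and H.~Schenck, \emph{Toric varieties}, Grad. Stud. Math. 124, American Mathematical Society, 2011.

\bibitem[Cut]{Cut} S.~D.~Cutkosky, \emph{Zariski decomposition of divisors on algebraic varieties}, Duke Math. J. \textbf{53} (1986).

\bibitem[vdG]{vdG} G.~van der Geer, \emph{Hilbert modular surfaces}, Springer, 1988.

\bibitem[Igu]{Igu} J.-I.~Igusa, \emph{A desingularization problem in the theory of Siegel modular functions}, Math. Ann. \textbf{168} (1967).

\bibitem[KLM]{KLM} A.~K\"uronya, V.~Lozovanu and C.~Maclean, \emph{Volume functions of linear series}, Math. Ann. \textbf{356} (2013), arXiv:1008.3986.

\bibitem[Lan]{Lang} S.~Lang, \emph{Algebra}, revised 3rd ed., Springer, 2002.

\bibitem[Laz]{Laz} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

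\bibitem[LvdP]{LvdP} J.~H.~Loxton and A.~J.~van der Poorten, \emph{Arithmetic properties of certain functions in several variables III}, Bull. Austral. Math. Soc. \textbf{16} (1977).

\bibitem[Mah]{Mah} K.~Mahler, \emph{Arithmetische Eigenschaften der L\"osungen einer Klasse von Funktionalgleichungen}, Math. Ann. \textbf{101} (1929).

\bibitem[Mes]{Mess} G.~Mess, \emph{Lorentz spacetimes of constant curvature}, Geom. Dedicata \textbf{126} (2007).

\bibitem[Nam]{Nam} Y.~Namikawa, \emph{Toroidal compactification of Siegel spaces}, Lecture Notes in Math. 812, Springer, 1980.

\bibitem[Ovs]{Ovs} V.~Ovsienko, \emph{Shadow sequences of integers, from Fibonacci to Markov and back}, arXiv:2111.02553.

\bibitem[Pen]{Pen} R.~C.~Penner, \emph{The decorated Teichm\"uller space of punctured surfaces}, Comm. Math. Phys. \textbf{113} (1987).

\bibitem[RG]{RG} M.~Raynaud and L.~Gruson, \emph{Crit\`eres de platitude et de projectivit\'e}, Invent. Math. \textbf{13} (1971).

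\end{thebibliography}

\end{document}
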